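\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\D}{\mathsf D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Scattering for the 2D Gross--Pitaevskii equation]{Scattering for the two-dimensional Gross--Pitaevskii equation with unweighted data of arbitrarily low angular regularity}
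\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gross--Pitaevskii equation in the plane near the constant state, and prove that small perturbations scatter to solutions of the linearized equation. No spatial weight and no symmetry are assumed. The density perturbation and the gradient of the data are measured in a norm arbitrarily close to that of $\dot H^{-1/2}\cap L^2$, with an arbitrarily small positive number of angular derivatives. We also show that, as the angular regularity tends to zero, the index $-1/2$ is the limit of the iteration argument.
\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for the Gross--Pitaevskii equation in the plane:
\begin{equation}\label{GP}
\begin{cases}
(i\p_t+\Delta)\psi=(|\psi|^2-1)\psi,\quad t\in\R,\ x\in\R^2,\\
\psi|_{t=0}=\psi_0,
\end{cases}
\end{equation}
where $\psi$ is complex valued and tends to $1$ at spatial infinity. This is a basic model for superfluids and Bose--Einstein condensates. It conserves the energy $\int|\nabla\psi|^2+\frac12(|\psi|^2-1)^2\,dx$. B\'ethuel and Saut (\cite{BS}) proved global well-posedness in $1+H^1$. G\'erard (\cite{Ge}) proved that each $\psi_0$ of finite energy gives a unique global solution which is continuous for the distance $\|\psi-\psi'\|_{L^\infty+H^1}+\||\psi|^2-|\psi'|^2\|_{L^2}$.

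The linearization of \eqref{GP} at $\psi=1$ is
\begin{equation}\label{lin}
(i\p_t+\Delta)u-2\re u=0,
\end{equation}
with the dispersion relation $\om(\rho):=\rho\sqrt{2+\rho^2}$. Long waves of the form $|\psi|^2-1=\la^2Q(\la x_1,\la^2x_2)$, $\la\ll1$, formally obey the KP-I equation. Their $\dot H^{-s}$ norm has size $\la^{1/2-s}$, so the critical space at low frequency is $\dot H^{-1/2}$.

We begin with the earlier work on the asymptotic stability of $\psi=1$, which is summarized in Table~\ref{tab}. Gustafson, Nakanishi, and Tsai proved small data scattering in dimension $d\ge4$ in \cite{GNT1}, and for $d=3$ in a weighted space in \cite{GNT3}. For $d=3$, Guo, Hani, and Nakanishi (\cite{GHN}) replaced the weight by angular regularity.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
 & weighted data & unweighted data\\
\hline
$d\ge4$ & \multicolumn{2}{|c|}{scattering \cite{GNT1}}\\
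\hline
$d=3$ & scattering \cite{GNT3} & scattering, with angular regularity \cite{GHN}\\
\hline
$d=2$ & final state problem \cite{GNT2} & Theorem~\ref{main}\\
\hline
\end{tabular}
\caption{Small perturbations of $\psi=1$ in $\R^d$}\label{tab}
\end{center}
\end{table}

The plane differs in two ways. There are travelling waves of arbitrarily small energy (\cite{BS}, \cite{BGS2}), which approach KP-I solitary waves after rescaling (\cite{BGS1}). Hence small energy does not imply scattering. Moreover, the equation for $\psi-1$ has resonant quadratic terms, while a nonzero free wave does not belong to $L^3(\R^{1+2})$, even for Schwartz data. Hence Strichartz estimates, including the radially improved ones behind \cite{GHN}, cannot control these terms. In \cite{GNT2}, Gustafson, Nakanishi, and Tsai constructed planar solutions with prescribed small, localized final states, and left open whether small localized initial data disperse. We know of no published scattering result for the Cauchy problem \eqref{GP}.

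The purpose of this paper is to prove scattering for \eqref{GP} without any localization, in a class arbitrarily close to the critical one. We use the normal form of \cite{GNT2}. Put
\[
G:=(2-\Delta)^{-1},\quad U:=\sqrt{-\Delta G},\quad H:=\om(|\nabla|),
\]
and write $\psi=1+u$, $u=u_1+iu_2$, $q:=|\psi|^2-1=2u_1+|u|^2$. Then \eqref{GP} reads
\begin{equation}\label{real}
\p_tu_1=-\Delta u_2+qu_2,\qquad \p_tu_2=\Delta u_1-q(1+u_1).
\end{equation}
Define $z=z_1+iz_2$ by
\begin{equation}\label{nf}
Uz_1=u_1+G|u|^2=G(q-\Delta u_1),\qquad z_2=u_2.
\end{equation}
By \eqref{real} we have $\p_tq=-2\Delta u_2-2\nabla\cdot(u_1\nabla u_2-u_2\nabla u_1)$, and therefore
\begin{equation}\label{z1}
\p_tUz_1=-\Delta u_2-G\nabla\cdot\big(4u_1\nabla u_2+\nabla(|u|^2u_2)\big).
\end{equation}
Since $q=2Uz_1+U^2|u|^2$, we arrive at
\begin{equation}\label{eqz}
\begin{split}
(i\p_t-H)z=\NN(z):={}&(2Uz_1+U^2|u|^2)u_1\\
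&-4iH^{-1}\nabla\cdot(u_1\nabla z_2)+iU(|u|^2z_2).
\end{split}
\end{equation}
The quadratic part of $\NN$ is
\[
\NN_2(z)=2(Uz_1)^2-4iH^{-1}\nabla\cdot(Uz_1\nabla z_2).
\]

\begin{defn}
For $k\in\Z$, let $\Pi_k$ be the projection onto the $k$-th angular mode, that is, onto functions of the form $g(r)e^{ik\vartheta}$. We put $\LR{\Omega}^\delta:=\sum_k\LR{k}^\delta\Pi_k$ and
\[
\|f\|_{\mathcal H^\delta}:=\|\LR{\Omega}^\delta f\|_{\dot H^{-\frac12-\delta}}+\|\LR{\Omega}^\delta f\|_{\dot H^{\delta}}.
\]
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
For every $\delta\in(0,\frac12)$ there exists $\e_0>0$ with the following property. Suppose that $\psi_0\in1+L^4(\R^2)$ and
\begin{equation}\label{small}
\|\nabla\psi_0\|_{\mathcal H^\delta}+\big\||\psi_0|^2-1\big\|_{\mathcal H^\delta}\le\e_0.
\end{equation}
Then the solution of \eqref{GP} satisfies $\|\psi(t)-1\|_{L^4\cap L^\infty}\to0$ as $|t|\to\infty$. Moreover, there are solutions $u_\pm$ of \eqref{lin} with $\nabla u_\pm,\re u_\pm\in C(\R;L^2)$ such that
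\[
\lim_{t\to\pm\infty}\Big(\|\nabla(\psi-u_\pm)(t)\|_{L^2}+\|\re(\psi-1-u_\pm)(t)\|_{L^2}\Big)=0.
\]
\end{thm}

\begin{rem}
Since $\dot H^{1/2}\subset L^4$, the assumption $\psi_0\in1+L^4$ only fixes the constant at infinity. Condition \eqref{small} holds for every small Schwartz perturbation of $1$, so the question from \cite{GNT2} has a positive answer. It is much weaker than localization, because $\mathcal H^\delta$ is preserved by the group $e^{-itH}$. We do not treat the endpoint $\delta=0$.
\end{rem}

The next theorem shows that iteration cannot lower the index $\frac12$ when the angular regularity is arbitrarily small. Here $Uz$ plays the role of $(q,\nabla\psi)$, so the norm below corresponds to $\dot H^{-s}$ at low frequency.

\begin{thm}\label{sharp}
Let $s,\sigma\ge0$ and $s+\sigma<\frac12$, and put $\|f\|_{s,\sigma}:=\|\LR{\Omega}^\sigma U^{1-s}f\|_{H^1}$. There is no constant $C$ such that, for all $f\in H^1$,
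\[
\sup_{t>0}\Big\|\int_0^te^{-i(t-t')H}\NN_2(e^{-it'H}f)\,dt'\Big\|_{s,\sigma}\le C\|f\|_{s,\sigma}^2.
\]
\end{thm}

\begin{rem}
Our starting point is an idea of Hirayama, Kinoshita, and Okamoto (\cite{HKO}), who studied the local theory of a system of quadratic derivative Schr\"odinger equations. They cut the frequency plane into $A$ sectors and use that a radial function has only the fraction $1/A$ of its mass in each. Since the interaction ties the sectors of the three waves together, this gives a gain which fails for general data. For angular frequency $K$ the fraction is $O(K/A)$. We use this to control two waves which generate a much longer one, and interpolate with an estimate of Loomis--Whitney type so that only a small power of $K$ is lost.

Globally in time, this leaves a divergent sum over small modulations. We sum it at the cost of a logarithm of the \emph{largest} angular frequency (Lemma~\ref{transfer}). That loss is then recovered from a nondegeneracy of the resonant triangles of $\om$ (Lemma~\ref{osc}).
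\end{rem}

\begin{rem}
Nonlinear Loomis--Whitney inequalities go back to \cite{BCW} and \cite{BHT}, and were applied to the Zakharov system in \cite{BHHT}. Lemma~\ref{osc} uses the method of Christ, Li, Tao, and Thiele (\cite{CLTT}). Candy and Herr (\cite{CH}) treated resonances in three dimensions by combining $V^2$ spaces with a small amount of angular regularity. Bejenaru, Borges, and Chan (\cite{BBC}) recently transferred a trilinear restriction estimate to low modulation $V^2$ functions in three dimensions. Their input is an estimate below $L^1$ for free waves, which has no analogue in the plane.
\end{rem}

\noindent{\bf Notation.}
The letters $N,\mu,\la$ denote elements of $2^{\Z}$, and $K,K'$ denote elements of $\{1,2,4,\dots\}$. We write $P_N$ for the sharp Fourier projection onto $\{N\le|\xi|<2N\}$ and $Z_K:=\sum_{K\le1+|k|<2K}\Pi_k$. Each $\Pi_k$ commutes with the Fourier transform. The symbol $v^\#$ stands for $v$ or $\overline v$. We fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We put $\II f(t):=\int_0^te^{-i(t-t')H}f(t')\,dt'$. The symbol of $U$ is $U(\rho)=\rho/\sqrt{2+\rho^2}$, and we often use
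\[
\om'(\rho)\sim\LR{\rho},\qquad\om''(\rho)\sim U(\rho),\qquad U(\rho)\LR{\rho}\sim\rho.
\]
Constants $C,c>0$ may change from line to line.

Section~2 contains the trilinear estimate on which everything rests. Theorem~\ref{main} is proved in Section~3, and Theorem~\ref{sharp} in Section~4.

\section{Trilinear estimates}

We work with functions of bounded quadratic variation, as in \cite{KT} and \cite{HHK}.

\begin{defn}
(i) For a Hilbert space $\EE$, let $V^2(\EE)$ be the space of right-continuous $F:\R\to\EE$ with
\[
\|F\|_{V^2}:=\sup_t\|F(t)\|+\sup_{t_0<\dots<t_n}\Big(\sum_j\|F(t_j)-F(t_{j-1})\|^2\Big)^{1/2}<\infty.
\]
The profile of $v$ is $e^{itH}v(t)$, and $V$ is the space with the norm $\|v\|_V:=\|e^{itH}v\|_{V^2(L^2)}$. The operator $Q_{\le M}$ multiplies the time Fourier transform of the profile by $\chi(\cdot/M)$, and $Q_{>M}:=1-Q_{\le M}$.

(ii) We say that $v$ has frequency $N$ if $v=P_Nv$. We say that it has angular size $K$ if $\Pi_kv=0$ unless $K/4\le1+|k|\le4K$.
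\end{defn}

We need the following standard facts (see \cite[Section 2]{HHK}).
\begin{enumerate}
\item[(V1)] Every $F\in V^2$ has limits as $t\to\pm\infty$.
\item[(V2)] $\|Q_{\le M}v\|_V\lesssim\|v\|_V$ and $\|Q_{>M}v\|_{L^2_{tx}}\lesssim M^{-1/2}\|v\|_V$. The same holds for the corresponding time multipliers on $V^2(\EE)$.
\item[(V3)] Every $F\in V^2(\EE)$ is a sum $\sum_{n\ge0}F_n$ of $\EE$-valued step functions, where $F_n$ has $O(4^n)$ steps and $\sup_t\|F_n(t)\|\lesssim2^{-n}\|F\|_{V^2}$.
\item[(V4)] For $f\in C(\R;L^2)$, we have $\|\II f\|_V\lesssim\sup|\int f\overline w\,dxdt|$, where $w$ has bounded support in time and $\|w\|_V\le1$.
\end{enumerate}

The key to Theorem~\ref{main} is the following estimate. It loses nothing in the larger angular size $K'$.

\begin{prop}\label{key}
Let $v,v',w\in V$ have frequencies $N,N',N_0$, and let $w$ have bounded support in time. Suppose that $v$ and $v'$ have angular sizes $K\le K'$. Put
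\[
\mu:=\min(N,N',N_0),\quad\la:=\max(N,N',N_0),\quad\Gamma:=\min\Big(1,\frac{K^2N_0}{\la}\Big)^{\frac18}.
\]
Then, for $0<\epsilon\le\frac12$,
\begin{equation}\label{keyest}
\Big|\int v^\#v'^\#w^\#\,dxdt\Big|\lesssim_\epsilon\frac{K^\epsilon\,\Gamma}{U(\mu)^{\frac12+\epsilon}U(\la)}\|v\|_V\|v'\|_V\|w\|_V.
\end{equation}
\end{prop}

We prepare some linear and bilinear estimates. By the Cauchy--Schwarz inequality, a trigonometric polynomial $p$ of degree $O(K)$ satisfies
\begin{equation}\label{bern}
\|p\|_{L^\infty(\T)}\lesssim K^{1/2}\|p\|_{L^2(\T)}.
\end{equation}
Hence, if $f$ has only modes $|k|\lesssim K$ and $\mathfrak D$ is a sector of aperture $O(1/A)$, then
\begin{equation}\label{equi}
\|\widehat f\|_{L^2(\mathfrak D)}\lesssim(K/A)^{1/2}\|\widehat f\|_{L^2}.
\end{equation}
For radial $f$, this is the inequality exploited in \cite{HKO}.

\begin{prop}[{\cite[Lemma 1.4]{GNT2}}]\label{str}
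If $f$ has frequency $N$, then $\|e^{-itH}f\|_{L^4_{tx}}\lesssim\|f\|_{L^2}$, uniformly in $N$. If $f$ is a Schwartz function whose Fourier support is a compact subset of $\R^2\setminus\{0\}$, then $\|e^{-itH}f\|_{L^\infty}=O(|t|^{-1})$.
\end{prop}

Below we use bipolar coordinates. For fixed $\xi$, put $\rho_1=|\eta|$, $\rho_2=|\xi-\eta|$, $\rho_3=|\xi|$, and let $\D$ be twice the area of the triangle with these sides. On each side of the line $\R\xi$,
\begin{equation}\label{heron}
\begin{gathered}
d\eta=\frac{\rho_1\rho_2}{\D}\,d\rho_1d\rho_2,\\
4\D^2=(\rho_1+\rho_2+\rho_3)(\rho_2+\rho_3-\rho_1)(\rho_1+\rho_3-\rho_2)(\rho_1+\rho_2-\rho_3).
\end{gathered}
\end{equation}

\begin{prop}\label{bil}
Let $v=e^{-itH}f$ and $v'=e^{-itH}g$ have frequencies $N$ and $N'$.

{\rm(i)} If $N\le N'$, then $\|v^\#v'^\#\|_{L^2_{tx}}\lesssim(N/N')^{1/2}\|f\|_{L^2}\|g\|_{L^2}$.

{\rm(ii)} If $\mu\ll\la\sim N\sim N'$ and $f$ has angular size $K$, then
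\[
\|P_\mu(v\overline{v'})\|_{L^2_{tx}}\lesssim(K^2\mu/\la)^{1/4}\|f\|_{L^2}\|g\|_{L^2}.
\]
\end{prop}

\begin{proof}
(i) By Proposition~\ref{str}, we may assume $N\ll N'$. By Plancherel's theorem and the Cauchy--Schwarz inequality, it is enough to bound
\[
\int_{\rho_1\in[N,2N],\ \rho_2\in[N',2N']}\delta\big(\tau-\om(\rho_2)\mp\om(\rho_1)\big)\,d\eta
\]
by $CN/N'$, uniformly in $(\tau,\xi)$. Put $d_\pm:=\rho_1\pm(\rho_2-\rho_3)$. Then $\D\sim N'N^{1/2}\min(d_+,d_-)^{1/2}$. On the support of the delta function, $\rho_2$ is a function of $\rho_1$ on an interval, and
\[
|d\rho_2/d\rho_1|=\om'(\rho_1)/\om'(\rho_2)\le1-cU(N')^2.
\]
So $d_\pm$ increase at a rate $\gtrsim U(N')^2$, and $\int_{d_\pm>0}d_\pm^{-1/2}d\rho_1\lesssim N^{1/2}/U(N')$. By \eqref{heron}, the integral is at most
\[
C\frac{NN'}{\LR{N'}N'N^{1/2}}\cdot\frac{N^{1/2}}{U(N')}\sim\frac N{N'}.
\]

(ii) Put $A:=\la/\mu$. Cut the plane into the annuli $\{l\mu\le|\xi|<(l+1)\mu\}$, and into $A$ equal sectors with central angles $\vartheta_j$. Let $f_{l,j}$ be the Fourier restriction of $f$ to a cell, and $g_{l,j}$ that of $g$ to the $2\mu$-neighbourhood of the cell. Then $P_\mu(v\overline{v'})=\sum_{l,j}h_{l,j}$, where $h_{l,j}:=P_\mu(e^{-itH}f_{l,j}\,\overline{e^{-itH}g_{l,j}})$.

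The Hessian of $\om(|\cdot|)$ is $O(\LR{\la}/\la)$ at frequency $\la$. Therefore, on the space-time Fourier support of $h_{l,j}$,
\[
\Big|\frac{\tau}{\om'(l\mu)|\xi|}+\cos(\arg\xi-\vartheta_j)\Big|\lesssim\frac1A.
\]
For given $(\tau,\xi)$ and $l$, this holds for $O(A^{1/2})$ indices $j$. Proposition~\ref{str} and \eqref{equi}, applied on the $l$-th annulus, give
\[
\begin{split}
\Big\|\sum_jh_{l,j}\Big\|_{L^2_{tx}}^2&\lesssim A^{\frac12}\sum_j\|f_{l,j}\|_{L^2}^2\|g_{l,j}\|_{L^2}^2\\
&\lesssim KA^{-\frac12}\Big(\sum_j\|f_{l,j}\|_{L^2}^2\Big)\Big(\sum_j\|g_{l,j}\|_{L^2}^2\Big).
\end{split}
\]
We take square roots and sum in $l$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{cor}\label{bilV}
Let $v,v'\in V$ have frequencies $N,N'$ and norms at most $1$. If $N\le N'$ and $0\le\theta<\frac12$, then
\begin{equation}\label{b1}
\|v^\#v'^\#\|_{L^2_{tx}}\lesssim_\theta(N/N')^\theta.
\end{equation}
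If $\mu\ll\la\sim N\sim N'$ and one of $v,v'$ has angular size $K$, then
\begin{equation}\label{b2}
\|P_\mu(v\overline{v'})\|_{L^2_{tx}}\lesssim\min(1,K^2\mu/\la)^{1/8}.
\end{equation}
\end{cor}

\begin{proof}
Write $v=\sum v_n$ and $v'=\sum v'_{n'}$ by (V3). Proposition~\ref{str} gives $\|v_n\|_{L^4_{tx}}\lesssim2^{-n/2}$, and likewise for $v'_{n'}$. Let $\beta$ be the constant for free waves in Proposition~\ref{bil}. Summing squares over pairs of steps bounds the contribution of $(v_n,v'_{n'})$ by $C\beta$. Finally,
\[
\sum_{n,n'}\min(\beta,2^{-(n+n')/2})\lesssim_a\min(1,\beta)^a\qquad(0\le a<1).\qedhere
\]
\end{proof}

\subsection{Low modulation interactions}

In this subsection, $N_1\le N_2$, $N_1\sim\mu$, and $N_2\sim\la$. With a small absolute constant $c_0$, we put
\begin{equation}\label{Ldef}
L:=c_0U(\mu)U(\la)^2,\qquad\Lambda:=2+\la+\mu^{-1}.
\end{equation}
Let $I_j:=\om([N_j/2,4N_j])$ and
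\[
\mathcal R:=\{\tau\in\R^3\mid\tau_1\in I_1,\ \tau_2\in I_2,\ |\tau_3-\tau_1-\tau_2|\le12L\}.
\]
For $\tau\in\mathcal R$, we write $\rho_j:=\om^{-1}(\tau_j)$, $c_j:=\om'(\rho_j)$, and $m:=\tau_3-\tau_1-\tau_2$.

\begin{lemm}\label{geom}
On $\mathcal R$ we have
\[
\max(\rho_1,\rho_2)<\rho_3<\rho_1+\rho_2,\qquad\rho_3-\rho_1\sim\la,\qquad\D\sim\mu\la U(\la).
\]
\end{lemm}

\begin{proof}
We have
\[
\om(\rho_1+\rho_2)-\om(\rho_1)-\om(\rho_2)=\int_0^{\rho_1}\!\!\int_0^{\rho_2}\om''(r+r')\,drdr'\sim\mu\la U(\la).
\]
If $c_0$ is small, then $|m|$ is much smaller than this quantity, and also than $\tau_1$ and $\tau_2$. This gives the first claim, together with $\tau_3-\tau_1\sim\om(\la)$ and $\om(\rho_1+\rho_2)-\tau_3\sim\mu\la U(\la)$. Hence $\rho_3-\rho_1\sim\la$ and $\rho_1+\rho_2-\rho_3\sim\mu U(\la)^2$. The first three factors of $4\D^2$ in \eqref{heron} are comparable to $\la$, $\la$, and $\mu$.
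\end{proof}

Thus $\rho_1,\rho_2,\rho_3$ are the sides of a nondegenerate triangle. For $j=1,2$, let $\al_j$ be its angle between the sides $\rho_j$ and $\rho_3$. Fix $\zeta\in C_0^\infty((\frac12,4))$ with $\zeta=1$ on $[1,2]$, and put
\[
b(\tau):=\zeta\Big(\frac{\rho_1}{N_1}\Big)\zeta\Big(\frac{\rho_2}{N_2}\Big)\chi\Big(\frac m{6L}\Big)\frac1\D\prod_{j=1}^3\Big(\frac{\rho_j}{c_j}\Big)^{1/2}.
\]
By Lemma~\ref{geom}, $b$ is smooth, is supported in $\mathcal R$, and satisfies
\begin{equation}\label{bsize}
|b|\lesssim\mu^{-1/2}\LR{\mu}^{-1/2}\la^{-1}.
\end{equation}
The numbers $\rho_j,\D,L$ and their reciprocals are $O(\Lambda^C)$. So each derivative of $b,\al_1,\al_2$ is $O(\Lambda^C)$ on $\mathcal R$, with $C$ depending on its order.

For $f_j\in L^2(\R\times\T)$, we define
\[
S_m(f_1,f_2,f_3):=\int b\,f_1(\tau_1,\phi+\al_1)f_2(\tau_2,\phi-\al_2)\overline{f_3(\tau_3,\phi)}\,d\phi\,d\tau_1d\tau_2,
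\]
where $\tau_3=\tau_1+\tau_2+m$, and $T_t:=\int e^{itm}S_m\,dm$. Expanding $f_j=\sum_kf_{j,k}(\tau)e^{ik\phi}$ gives
\begin{equation}\label{modes}
S_m=2\pi\sum_{k_1,k_2}\int b\,e^{i(k_1\al_1-k_2\al_2)}f_{1,k_1}(\tau_1)f_{2,k_2}(\tau_2)\overline{f_{3,k_1+k_2}(\tau_3)}\,d\tau_1d\tau_2.
\end{equation}
Let $K\le K'$. Let $\EE_1,\EE_2,\EE_3$ be, in any order, the subspaces of $L^2(\R\times\T)$ given by angular size $K$, by angular size $K'$, and by $|k|\le8K'$. We put
\[
\MM:=\sup_m\|S_m\|_{\EE_1\times\EE_2\times\EE_3\to\C}.
\]
When $m$ is fixed, we write $(x,y)$ for $(\tau_1,\tau_2)$.

\begin{lemm}\label{LW}
We have $\MM\lesssim(\mu\la U(\la))^{-1/2}\min(1,K\mu/\la)^{1/2}$.
\end{lemm}

\begin{proof}
Let $\|f_j\|=1$. By \eqref{bern}, the $\phi$-integral in $S_m$ is at most $CK^{1/2}|b|\prod_j\|f_j(\tau_j,\cdot)\|_{L^2(\T)}$. Since $|I_1|\sim\mu\LR{\mu}$, Young's inequality and \eqref{bsize} give
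\[
|S_m|\lesssim K^{1/2}\la^{-1}\lesssim(\mu\la U(\la))^{-1/2}(K\mu/\la)^{1/2}.
\]

For the other bound, put $r=x+y$. We apply the Cauchy--Schwarz inequality first in $(r,\phi)$, and then along the segment $x+y=r$. This gives
\[
|S_m|^2\lesssim\|b\|_{L^\infty}^2\int_{I_1\times I_2}\int\!\!\int_\T|f_1(x,\phi+\Theta(r))|^2|f_2(y,\phi)|^2\,d\phi\,dr\,dxdy,
\]
where $r$ runs over the interval $(x+I_2)\cap(y+I_1)$ and
\[
\Theta(r):=\al_1(x,r-x)+\al_2(r-y,y)\in(0,2\pi).
\]
The law of cosines yields $\p\al_1/\p\rho_2=\rho_2/\D$ and $\p\al_1/\p\rho_3=-\rho_2\cos\al_2/\D$, and the symmetric formulas for $\al_2$. Since $\om'$ is increasing, Lemma~\ref{geom} shows that
\[
\p_y\al_1=\frac{\rho_2}\D\Big(\frac1{c_2}-\frac{\cos\al_2}{c_3}\Big)>0,\qquad
\p_x\al_2\ge\frac{\rho_1(c_3-c_1)}{\D c_1c_3}\gtrsim\frac1{\LR{\mu}\LR{\la}}.
\]
So $\Theta'\gtrsim(\LR{\mu}\LR{\la})^{-1}$. Using $\Theta$ as a variable, we obtain
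\[
|S_m|^2\lesssim\|b\|_{L^\infty}^2\LR{\mu}\LR{\la}\lesssim(\mu\la U(\la))^{-1}.\qedhere
\]
\end{proof}

The next lemma gains a power of the larger angular size.

\begin{lemm}\label{osc}
There are absolute constants $C,c>0$ such that $\MM\lesssim K^{1/2}\Lambda^C(K')^{-c}$.
\end{lemm}

\begin{proof}
Every term of \eqref{modes} has $1+|k|\gtrsim K'$, where $k=(k_1,k_2)$. One of the indices $k_1,k_2,k_1+k_2$ takes only $O(K)$ values. By Young's inequality for sequences, it suffices to prove
\begin{equation}\label{osc1}
\Big|\int b\,e^{i\ell\Psi}g_1(x)g_2(y)g_3(x+y)\,dxdy\Big|\lesssim\Lambda^C\ell^{-c}\prod_j\|g_j\|_{L^2}
\end{equation}
for $\ell\ge1$ and $\Psi=\nu_1\al_1+\nu_2\al_2$, $\nu\in S^1$. (The term $k=0$ is trivially $O(\Lambda^C)$.) We normalize $\|g_j\|_{L^2}=1$ and put $\LL:=\p_x\p_y(\p_x-\p_y)$.

\smallskip
\noindent\emph{Step 1.} We claim that, uniformly in $\nu\in S^1$ and $|m|\le12L$,
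\begin{equation}\label{sub}
\big|\{(x,y)\in I_1\times I_2\mid|\LL\Psi|\le\eta\}\big|\lesssim\Lambda^C\eta^c\qquad(\eta>0).
\end{equation}
Put $e_j:=(1+\tau_j^2)^{1/2}$, so that $p_j:=\rho_j^2=e_j-1$. Note that $\D^2$ is a polynomial in $(p_1,p_2,p_3)$. By the law of cosines, so is $p_j\D\,\p\al_i/\p p_j$. Also $dp_j/d\tau_j=\tau_j/e_j$. Hence there are an integer $n$ and a polynomial $\mathcal P$ such that
\[
\LL\Psi=\D^{-1}(\D^2p_1p_2p_3e_1e_2e_3)^{-n}\,\mathcal P(x,y,m,\nu,e_1,e_2,e_3)
\]
whenever the $\tau_j$ are positive and the triangle is nondegenerate.

Fix $\nu\in S^1$ and $|m|\le\frac12$. We show that $\LL\Psi$ does not vanish identically. For $x\sim y\to\infty$, we have $p_j=\tau_j-1+O(x^{-1})$ and $\cos(\al_1+\al_2)=(p_3-p_1-p_2)/(2\rho_1\rho_2)$. Therefore
\[
\al_1=\arctan\sqrt{y/x}+O(x^{-1}),\qquad\al_1+\al_2=\frac\pi2-\frac{1+m}{2\sqrt{xy}}+O(x^{-2}).
\]
These expansions can be differentiated, because the angles are analytic in $(1/x,y/x)$ near $1/x=0$. A direct computation gives
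\[
\LL\arctan\sqrt{y/x}=-\frac1{8(xy)^{3/2}},\qquad\LL\frac1{\sqrt{xy}}=\frac{3(x-y)}{8(xy)^{5/2}}.
\]
Write $\Psi=(\nu_1-\nu_2)\al_1+\nu_2(\al_1+\al_2)$. The first formula shows $\LL\Psi\not\equiv0$ if $\nu_1\ne\nu_2$, and the second does so if $\nu_1=\nu_2$.

Now consider the product over all eight choices of signs,
\[
\mathcal P^*:=\prod\mathcal P(x,y,m,\nu,\pm e_1,\pm e_2,\pm e_3).
\]
It is even in each $e_j$, so it is a polynomial in $(x,y,m,\nu)$. Each factor is real analytic in $(x,y)\in\R^2$. Analytic continuation in $\C^2$ around a generic point of the line $\tau_j=i$ changes the sign of $e_j$ alone. So if one factor vanished identically, all would, which we have excluded. Thus $\mathcal P^*(\cdot,\cdot,m,\nu)$ is a nonzero polynomial. By compactness of $[-\frac12,\frac12]\times S^1$, its largest coefficient is $\gtrsim1$ in modulus.

For polynomials $P$ of bounded degree with a coefficient $\gtrsim1$ in modulus, one has $|\{|P|\le\eta\}\cap[-R,R]^2|\lesssim R^2\eta^c$ for $R\ge1$ (see \cite{CW}). Since $12L\le\frac12$ and $|\mathcal P^*|\lesssim\Lambda^C|\LL\Psi|$ on $I_1\times I_2$, we get \eqref{sub}.

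\smallskip
\noindent\emph{Step 2.} Let $P$ be a real polynomial of degree at most three with $\LL P=\beta\ne0$. We claim that, for compactly supported $g_j$,
\begin{equation}\label{cubic}
\Big|\int e^{iP}g_1(x)g_2(y)g_3(x+y)\,dxdy\Big|\lesssim|\beta|^{-1/6}\prod_j\|g_j\|_{L^2}.
\end{equation}
Polynomials in $x$, in $y$, or in $x+y$ can be absorbed into the $g_j$, so we may take $P=\frac\beta2x^2y$. By the Cauchy--Schwarz inequality in $x+y$, the square of the left side is at most
\[
\int\Big|\int e^{i(P(x+h,y-h)-P(x,y))}g_1(x+h)\overline{g_1(x)}g_2(y-h)\overline{g_2(y)}\,dxdy\Big|\,dh.
\]
The inner integral is at most $1$. Its phase is $\beta hxy$ plus functions of $(x,h)$ and of $(y,h)$. So by Plancherel's theorem it is also at most
\[
C|\beta h|^{-1/2}\|g_1(\cdot+h)g_1\|_{L^2}\|g_2(\cdot-h)g_2\|_{L^2}.
\]
Each of the last two factors has norm $1$ in $L^2_h$. Splitting at $|h|=|\beta|^{-1/3}$ proves \eqref{cubic}.

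\smallskip
\noindent\emph{Step 3.} Put $d:=\ell^{-2/7}$ and $\eta:=\ell^{-1/14}$. Cut $I_1\times I_2$ by the grid $d\Z^2$ into rectangles $I\times I'$, and choose a point in each. On each rectangle, replace $b$ by its value at that point and $\Psi$ by its cubic Taylor polynomial there. The total error in \eqref{osc1} is $O(\Lambda^C(d+\ell d^4))$.

By \eqref{cubic}, the rectangles with $|\LL\Psi|\ge\eta$ at the chosen point contribute at most
\[
C\Lambda^C(\ell\eta)^{-\frac16}\sum_{I,I'}\|g_1\|_{L^2(I)}\|g_2\|_{L^2(I')}\|g_3\|_{L^2(I+I')}\lesssim\Lambda^C(\ell\eta d^3)^{-\frac16}=\Lambda^C\ell^{-\frac1{84}}.
\]
The other rectangles lie in $E:=\{|\LL\Psi|\le\eta+C\Lambda^Cd\}$. By Young's inequality, $g_1(x)g_2(y)g_3(x+y)$ has norm at most $1$ in $L^{4/3}(\R^2)$. So they contribute $O(\Lambda^C|E|^{1/4})$, and \eqref{sub} completes the proof of \eqref{osc1}.
\end{proof}

We now pass from modulated free waves to $V^2$ functions.

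\begin{lemm}\label{transfer}
For $F_j\in V^2(\EE_j)$, we have
\[
\Big|\int T_t(F_1(t),F_2(t),F_3(t))\,dt\Big|\lesssim\big(\MM\log^3(\Lambda K')+\Lambda^{-2}\big)\prod_j\|F_j\|_{V^2}.
\]
\end{lemm}

\begin{proof}
Let $\|F_j\|_{V^2}=1$. For $f\in L^2(\R\times\T)$, write $f(\tau,\phi)=\int e^{ir\tau}f^\vee(r,\phi)\,dr$. By \eqref{modes}, $T_t(f_1,f_2,f_3)$ is a sum of $O(K'^2)$ terms of the form
\[
\int B_k(r_1-t,r_2-t,r_3-t)f_{1,k_1}^\vee(r_1)f_{2,k_2}^\vee(r_2)\overline{f_{3,k_1+k_2}^\vee(r_3)}\,dr.
\]
Up to a constant and reflections, $B_k$ is the Fourier transform of $be^{i(k_1\al_1-k_2\al_2)}$. Nine integrations by parts give $|B_k(r)|\lesssim(\Lambda K')^C\prod_j\LR{r_j}^{-3}$. Hence there is $R_0=(\Lambda K')^{C}$ such that
\begin{equation}\label{loc}
|T_t(f_1,f_2,f_3)|\lesssim R_0\prod_j\|\LR{r-t}^{-2}f_j^\vee\|_{L^2}.
\end{equation}
Put $R:=\Lambda^2R_0$, and let $J$ run over the intervals $[nR,(n+1)R)$, $n\in\Z$. Let $E_J$ be the orthogonal projection which multiplies $f^\vee$ by the characteristic function of the concentric interval $3J$. It preserves each $\EE_j$, and $\sum_J\|E_Jf\|^2\le3\|f\|^2$. We put $F_{j,J}(t):=1_J(t)E_JF_j(t)$.

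First we replace $F_j$ by $F_{j,J}$ on each $J$. By \eqref{loc}, the error at time $t$ is at most $CR_0R^{-1}h_1(t)h_2(t)h_3(t)$, where
\[
h_j(t):=\|\LR{r-t}^{-1}F_j(t)^\vee\|_{L^2}.
\]
For a constant function $F_j=f$, we have $\|h_j\|_{L^2\cap L^\infty}\lesssim\|f\|$. In general, (V3) then gives
\[
\|h_j\|_{L^3}\lesssim\sum_n(4^n2^{-3n})^{1/3}\lesssim1.
\]
So the total error is $O(\Lambda^{-2})$.

Next we claim that $a_{j,J}:=\|F_{j,J}\|_{V^2}$ satisfies
\begin{equation}\label{l3}
\sum_Ja_{j,J}^3\lesssim1.
\end{equation}
Indeed, $a_{j,J}$ is controlled by $\|E_JF_j(t_J)\|$, where $t_J$ is the left endpoint of $J$, plus the quadratic variation of $F_j$ on $J$. These variations are square summable in $J$. Also $\sum_J\|E_Jf\|^3\lesssim\|f\|^3$ for each fixed $f$. So (V3) bounds the $\ell^3_J$ norm of $\|E_JF_j(t_J)\|$ in the same way as above.

Fix $J$, and split $F_{j,J}=F_j'+F_j''$ with the time multiplier $\chi(\cdot/R^3)$. By (V2), $\|F_j''\|_{L^2_t}\lesssim R^{-3/2}a_{j,J}$. Both parts are $O(a_{j,J})$ in $L^\infty_t$ and $O(R^{1/2}a_{j,J})$ in $L^2_t$. By \eqref{loc}, the terms containing some $F_j''$ contribute $O(\Lambda^{-2}\prod_ja_{j,J})$.

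Write $F_j'(t)=\int e^{itm}g_j(m)\,dm$. The function $g_j$ is smooth, takes values in $\EE_j$, and is supported in $|m|\le2R^3$. Since $|J|=R$, we have $\|g_j(m)\|\lesssim Ra_{j,J}$, which we use for $|m|\le1/R$. By (V2) and the Cauchy--Schwarz inequality, each dyadic range of $|m|$ contributes $O(a_{j,J})$ to $\int\|g_j\|\,dm$. Therefore $\int\|g_j\|\,dm\lesssim a_{j,J}\log R$. By Fourier inversion,
\[
\int T_t(F_1',F_2',F_3')\,dt=2\pi\int_{\R^3}S_{m_3-m_1-m_2}\big(g_1(m_1),g_2(m_2),g_3(m_3)\big)\,dm_1dm_2dm_3,
\]
and this is $O(\MM\log^3R\,\prod_ja_{j,J})$. We sum in $J$ by \eqref{l3} and H\"older's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

We normalize the three norms to $1$. By orthogonality, we may assume that $w$ has only modes $|k|\le8K'$, and that the two largest frequencies are comparable. After conjugating and renaming the functions, the integral is $\int v_1v_2v_3$ or $\int v_1v_2\overline{v_3}$, where $v_j$ has frequency $N_j$ and $N_1\le N_2$.

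For $M>0$, we split the integral into four terms. In the \emph{low modulation term}, all three functions carry $Q_{\le M}$. In each of the three \emph{high modulation terms}, one function carries $Q_{>M}$, and the others carry $Q_{\le M}$ or the identity. All these integrals converge absolutely, since $w$ has bounded support in time. The low modulation term involves only frequencies with
\[
\big|\om(|\xi_1|)+\om(|\xi_2|)\pm\om(|\xi_3|)\big|\le6M,
\]
with the sign $+$ for the first integral and $-$ for the second.

For the first integral, and for the second if $N_3\le\la/4$, this forces $M\gtrsim\om(\la)$. So the low modulation term vanishes for $M=c\,\om(\la)$. By (V2) and \eqref{b1}, the integral is then $O(\om(\la)^{-1/2})$. With $L$ as in \eqref{Ldef}, we have
\[
\om(\la)^{-1/2}\lesssim L^{-1/2}(\mu/\la)^{1/2}\le L^{-1/2}\Gamma,
\]
which gives \eqref{keyest}.

It remains to treat $\int v_1v_2\overline{v_3}$ with $N_2\sim N_3\sim\la$ and $N_1\sim\mu$. We take $M=L$.

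\medskip
\noindent\underline{Case 1: High modulation terms}

We estimate the factor carrying $Q_{>L}$ by (V2), and the product of the other two in $L^2_{tx}$. If $N_0\sim\la$, then $\Gamma\sim1$ and we use \eqref{b1} with $\theta=0$. If $N_0\ll\la$, then $w=v_1$ and $\{v,v'\}=\{v_2,v_3\}$. We use \eqref{b2} when $Q_{>L}$ falls on $w$, and \eqref{b1} with $\theta=\frac18$ otherwise. In all cases the bound is $CL^{-1/2}\Gamma$, which is acceptable.

\medskip
\noindent\underline{Case 2: The low modulation term}

We may insert the factor $\chi(m/6L)$, where $m=\om(|\xi_3|)-\om(|\xi_1|)-\om(|\xi_2|)$ and $\xi_3=\xi_1+\xi_2$. Let $f_j(t)$ be the profile of $Q_{\le L}v_j$, and put
\[
F_j(t,\tau,\phi):=(\rho/\om'(\rho))^{1/2}\widehat{f_j}(t,\rho e^{i\phi}),\qquad\tau=\om(\rho),
\]
with $F_j=0$ for $\tau\le0$. This map is a constant multiple of an isometry, and it preserves angular modes. So $F_j\in V^2(\EE_j)$ and $\|F_j\|_{V^2}\lesssim1$.

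If $\xi_3=\rho_3e^{i\phi}$, then $\xi_1=\rho_1e^{i(\phi\pm\al_1)}$ and $\xi_2=\rho_2e^{i(\phi\mp\al_2)}$. By \eqref{heron}, the contribution of the upper signs is a constant multiple of $\int T_t(F_1,F_2,F_3)\,dt$. The lower signs reduce to the upper ones by the reflection $\phi\mapsto-\phi$.

Put $\MM_0:=(\mu\la U(\la))^{-1/2}\Gamma$, and note that $\MM_0\gtrsim\Lambda^{-2}$. Lemmas~\ref{LW} and \ref{osc} give
\[
\MM\lesssim\MM_0\min\big(1,(K\Lambda)^C(K')^{-c}\big)\le\MM_0(K\Lambda)^{\epsilon/2}(K')^{-c\epsilon/(2C)}.
\]
The negative power of $K'$ absorbs the logarithm of $K'$ in Lemma~\ref{transfer}. So the low modulation term is $O(\MM_0(K\Lambda)^\epsilon)$. Finally,
\[
\Lambda\lesssim\LR{\la}/U(\mu),\qquad\MM_0\lesssim\Gamma\,U(\mu)^{-1/2}U(\la)^{-1}\LR{\la}^{-1/2}.
\]
Since $\epsilon\le\frac12$, we obtain \eqref{keyest}.\qed

\section{Proof of the scattering}

Fix $0<\sigma\le\frac14$, and put
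\[
\kappa:=\frac\sigma8,\qquad\gamma:=\frac12-\kappa,\qquad W(N):=\max(N^\gamma,N)\sim U(N)^\gamma\LR{N}.
\]
We define Banach spaces $\BB\subset L^4(\R^2)$ and $X\subset C(\R;\BB)$ by the norms
\[
\|f\|_\BB:=\sum_{N,K}W(N)K^\sigma\|P_NZ_Kf\|_{L^2},\qquad\|z\|_X:=\sum_{N,K}W(N)K^\sigma\|P_NZ_Kz\|_V.
\]
By Bernstein's inequality, $\BB$ embeds into the Banach algebra
\[
\mathcal A:=\{f\in L^4\cap L^\infty\mid\nabla f\in L^2\}.
\]
The operator $G$ is convolution with a positive kernel of mass $\frac12$, so it is bounded on $\mathcal A$. Hence, for small $z\in\BB$, the equation
\begin{equation}\label{inv}
u_1=Uz_1-G(u_1^2+z_2^2)
\end{equation}
has a unique small solution $u_1\in\mathcal A$. Together with $u_2=z_2$, this inverts \eqref{nf} and defines $\NN(z)$. We first solve \eqref{eqz}.

\begin{thm}\label{mainz}
There exists $r>0$ such that, for every $z_0$ with $\|z_0\|_\BB\le r$, the equation
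\[
z=e^{-itH}z_0-i\II\NN(z)
\]
has a unique solution in the ball $\{\|z\|_X\le2r\}$. The map $z_0\mapsto z\in X$ is Lipschitz continuous, and the limits $z_\pm:=\lim_{t\to\pm\infty}e^{itH}z(t)$ exist in $\BB$.
\end{thm}

We expand $\NN$ in a power series. By a \emph{monomial} we mean an expression built from $Uz_1$ and $z_2$ by taking products and applying $G$. Its degree is the number of factors. The solution of \eqref{inv} is $u_1=\sum_{n\ge1}u^{(n)}$, where
\[
u^{(1)}=Uz_1,\quad u^{(2)}=-G\big((Uz_1)^2+z_2^2\big),\quad u^{(n)}=-G\sum_{j=1}^{n-1}u^{(j)}u^{(n-j)}\ \ (n\ge3).
\]
By the bound for the Catalan numbers, $u^{(n)}$ is a signed sum of at most $C^n$ monomials of degree $n$. So $\NN=\sum_{n\ge2}\NN_n$, where $\NN_n$ is a combination, with bounded coefficients, of at most $C^n$ terms of total degree $n$ of the forms
\begin{equation}\label{forms}
(Uz_1)\mathfrak m,\qquad(U^2\mathfrak m)\mathfrak m',\qquad H^{-1}\nabla\cdot(\mathfrak m\nabla z_2),\qquad U(\mathfrak m\mathfrak m'z_2).
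\end{equation}
Here $\mathfrak m,\mathfrak m'$ are monomials. We regard $\NN_n$ as a real $n$-linear map. By H\"older's inequality, it maps $\BB^n$ into $L^2$ with norm at most $C^n$. In particular, we may expand its arguments dyadically.

\begin{prop}\label{multi}
For all $n\ge2$, we have
\[
\|\II\NN_n(z^1,\dots,z^n)\|_X\le C^n\prod_j\|z^j\|_X.
\]
\end{prop}

\begin{proof}
The norm of $X$ is an $\ell^1$ sum. So we may assume that $z^j=P_{N_j}Z_{K_j}z^j$ and $\|z^j\|_V=1$, and aim at the bound $C^n\prod_jW(N_j)K_j^\sigma$. By (V4), we estimate $P_{N_0}Z_{K_0}\II\NN_n$ by pairing $\NN_n$ with $w=P_{N_0}Z_{K_0}w$, where $\|w\|_V\le1$.

The terms \eqref{forms} commute with rotations. Therefore only $K_0\lesssim n\max_jK_j$ occurs, and
\begin{equation}\label{Ksum}
\sum_{K_0}K_0^\sigma\lesssim n\max_jK_j^\sigma.
\end{equation}

\medskip
\noindent\underline{Case 1: $n=2$}

Let $\mu$ and $\la$ be the minimum and maximum of $N_0,N_1,N_2$, and let $K:=\min(K_1,K_2)$. We move $H^{-1}\nabla$ onto $w$. A derivative shifts angular modes by $\pm1$, so the two inputs still have angular sizes $K_1$ and $K_2$. The multipliers in $\NN_2$ cost at most $CU(N_1)U(N_2)\LR{\la}/\LR{N_0}$.

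We apply Proposition~\ref{key} with $\epsilon=\kappa$, and use $\Gamma\le(K^2N_0/\la)^{3\kappa}$. The resulting power of $K$ is $K^{7\kappa}\le K^\sigma$, which combines with \eqref{Ksum} to give $(K_1K_2)^\sigma$. Since $\LR{\la}\lesssim\LR{N_1}\LR{N_2}$, it remains to show
\[
\sum_{N_0}\frac{U(N_0)^\gamma U(N_1)^{1-\gamma}U(N_2)^{1-\gamma}}{U(\mu)^{\frac12+\kappa}U(\la)}\Big(\frac{N_0}\la\Big)^{3\kappa}\lesssim1,
\]
where the two largest frequencies are comparable. There are $O(1)$ terms with $N_0\sim\la$. Each is $O(1)$, because $1-\gamma=\frac12+\kappa$. If $N_0\ll\la$, then $\mu=N_0$ and $N_1\sim N_2\sim\la$. The term is then comparable to
\[
\Big(\frac{U(\la)}{U(N_0)}\Big)^{2\kappa}\Big(\frac{N_0}\la\Big)^{3\kappa}\le\Big(\frac{N_0}\la\Big)^\kappa,
\]
which is summable.

\medskip
\noindent\underline{Case 2: $n\ge3$}

Consider one term of \eqref{forms}, and relabel so that $N_1\ge\dots\ge N_n$. All intermediate products have Fourier support in $\{|\xi|\le2nN_1\}$. On such functions, $U^2$ is convolution with a measure of mass $O(n^2U(N_1)^2)$. To see this, use $U^2=1-2G$ if $N_1\ge1$, and $U^2=-\Delta G$ if $N_1<1$. We also write each $G$ as a convolution.

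Each form in \eqref{forms} contains a factor $U$, $U^2$ or $\nabla$. Hence the pairing with $w$ is bounded by
\[
C^nU(N_1)\frac{\LR{N_1}}{\LR{N_0}}\,\sup\Big|\int v_0^\#v_1^\#\cdots v_n^\#\,dxdt\Big|.
\]
The supremum is over $v_j$ of frequency $N_j$ with $\|v_j\|_V\le1$; here we used the translation invariance of $V$. We put $v_1v_3$ and $v_0v_2$ in $L^2_{tx}$, using \eqref{b1} with $\theta=\gamma$, and the other factors in $L^\infty_{tx}$. This bounds the supremum by
\[
C^n\Big(\frac{N_3}{N_1}\Big)^\gamma\min\Big(1,\frac{N_2}{N_0}\Big)^\gamma\prod_{j\ge4}W(N_j).
\]
We use $N^\gamma\le W(N)$ for $N=N_2,N_3$, and $W(N_0)/\LR{N_0}\lesssim N_0^\gamma$. In view of \eqref{Ksum}, it remains to bound
\[
\frac{U(N_1)^{1-\gamma}}{N_1^\gamma}\sum_{N_0}\min\Big(1,\frac{N_0}{N_2}\Big)^\gamma.
\]
The first factor is at most $U(N_1)^{1-2\gamma}\le1$. If $N_2\le N_1/(4n)$, then only $N_0\sim N_1$ occurs. Otherwise $N_0\le2nN_1\le8n^2N_2$. In both cases the sum is $O(n)$.
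\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainz}]
We have $\|e^{-itH}z_0\|_X=\|z_0\|_\BB$. If $\|z\|_X,\|z'\|_X\le2r$ and $r$ is small, summing Proposition~\ref{multi} over $n$ gives\[
\|\II\NN(z)\|_X\le Cr^2,\qquad\|\II\NN(z)-\II\NN(z')\|_X\le Cr\|z-z'\|_X.
\]
The contraction principle yields existence, uniqueness and Lipschitz dependence. By (V1), each $P_NZ_Ke^{itH}z(t)$ converges in $L^2$ as $t\to\pm\infty$. Dominated convergence in $(N,K)$ gives the limits in $\BB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\sigma=\delta/2$, and put $u_0:=\psi_0-1$. According to \eqref{nf}, we set
\[
z_0:=H^{-1}(|\psi_0|^2-1)+U\re u_0+i\im u_0.
\]
Note that $W(N)/N=\max(N^{-1/2-\kappa},1)$ and $\kappa<\sigma<\delta$. The Cauchy--Schwarz inequality in $(N,K)$ and \eqref{small} therefore give
\[
\|u_0\|_\BB+\|z_0\|_\BB\lesssim\e_0.
\]
Let $z$ be the solution from Theorem~\ref{mainz}, and define $u\in C(\R;\mathcal A)$ by \eqref{inv} and $u_2=z_2$. By the uniqueness of small solutions of \eqref{inv}, we have $u(0)=u_0$. Moreover, $u_1\in C(\R;H^1)$ and $q\in C(\R;L^2)$.

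We check that $u$ solves \eqref{real}. Since $\NN(z)\in C(\R;L^2)$, we have $\p_tz\in C(\R;H^{-1})$. The real and imaginary parts of \eqref{eqz} give the second equation of \eqref{real}, and \eqref{z1}. By duality, $g\mapsto G(fg)$ has norm $O(\|f\|_{\mathcal A})$ on $H^{-1}$. As $u$ is small in $\mathcal A$, taking difference quotients in \eqref{inv} shows that $u_1\in C^1(\R;H^{-1})$. It also shows that $g=\p_tu_1$ is the unique solution in $H^{-1}$ of
\[
g+2G(u_1g)=\p_tUz_1-2G(u_2\p_tu_2).
\]
The computation that led from \eqref{real} to \eqref{z1} uses only the Leibniz rule, and says exactly that $g=-\Delta u_2+qu_2$ solves this equation. So \eqref{real} holds. By the uniqueness in \cite{Ge}, $\psi=1+u$ is the solution of \eqref{GP}.

By Proposition~\ref{str} and density, $\|e^{-itH}f\|_{L^4\cap L^\infty}\to0$ for every $f\in\BB$. Thus $z(t)$ and $Uz(t)$ tend to zero in $L^4\cap L^\infty$ as $|t|\to\infty$. By \eqref{inv} and the smallness of $u$, so does $u(t)$. The functions
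\[
u_\pm(t):=U\re(e^{-itH}z_\pm)+i\im(e^{-itH}z_\pm)
\]
solve \eqref{lin}. With $d_\pm:=z-e^{-itH}z_\pm$, we have
\[
u-u_\pm=U\re d_\pm+i\im d_\pm-G|u|^2.
\]
As $t\to\pm\infty$,
\[
\|Ud_\pm\|_{H^1}+\|\nabla d_\pm\|_{L^2}\lesssim\|d_\pm\|_\BB\to0,\qquad\|G|u|^2\|_{H^1}\lesssim\|u\|_{L^4}^2\to0.
\]
This completes the proof.
\end{proof}

\section{The unboundedness of the second iterate}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $0<\la\ll1$, and define $f$ by
\[
\widehat f(\rho e^{i\phi}):=1_{[\la,5\la/4]}(\rho)\,\chi(\phi/\la),\qquad|\phi|\le\pi.
\]
Then $\|f\|_{L^2}\sim\la^{3/2}$ and $\|\LR{\Omega}f\|_{L^2}\lesssim\la^{-1}\|f\|_{L^2}$. By interpolation,
\[
\|f\|_{s,\sigma}\lesssim\la^{\frac52-s-\sigma}.
\]
Let $z=e^{-itH}f$ and $T=c\la^{-3}$, with a small constant $c$. Let $g$ be the Fourier restriction of $\II\NN_2(z)(T)$ to $\{|\xi|\ge\la\}$.

The products of $z$ with $\overline z$ do not contribute to $g$. The products of $z$ with $z$ have Fourier support in $\{|\xi|\le3\la,\ |\arg\xi|\le2\la\}$, and those of $\overline z$ with $\overline z$ have it in the opposite set. The former have the symbol
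\[
\frac12U(|\xi_1|)U(|\xi_2|)+\frac{\xi\cdot\xi_2}{\om(|\xi|)}U(|\xi_1|)\gtrsim\la^2,\qquad\xi=\xi_1+\xi_2,
\]
and their phase $\om(|\xi|)-\om(|\xi_1|)-\om(|\xi_2|)$ is $O(\la^3)$. So there is no cancellation in the time integral over $[0,T]$. The nonnegative function $\widehat f*\widehat f$ has integral comparable to $\la^6$ and support of measure $O(\la^3)$. Hence
\[
\|g\|_{L^2}\gtrsim T\la^2\|\widehat f*\widehat f\|_{L^2}\gtrsim\la^{7/2}.
\]

The function $\widehat g$ is supported in two sectors of aperture $O(\la)$. Let $g'$ be the part of $g$ with modes $|k|\le c'/\la$. By \eqref{equi}, the $L^2$ norm of $\widehat{g'}$ on these sectors is at most $\frac12\|\widehat g\|_{L^2}$ if $c'$ is small. So $\|g-g'\|_{L^2}\ge\frac12\|g\|_{L^2}$, and $\|g\|_{s,\sigma}\gtrsim\la^{\frac92-s-\sigma}$. Therefore
\[
\frac{\|\II\NN_2(z)(T)\|_{s,\sigma}}{\|f\|_{s,\sigma}^2}\gtrsim\la^{s+\sigma-\frac12},
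\]
which tends to infinity as $\la\to0$.
\end{proof}

\end{document}
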